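\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.06in]{geometry}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\II}{II}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inte}{int}
\newcommand{\dd}{\mathop{}\!\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ii}{\mathrm i}

\title[Milnor's conjecture for aspherical manifolds]
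{Solenoids and Milnor's Conjecture for Aspherical Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge5$ we construct a complete metric of positive Ricci curvature
on $\R^n$ that is preserved by a free and properly discontinuous action of
$\Q^{n-4}$. Milnor's finite generation conjecture therefore fails for
aspherical manifolds, already for quotients of $\R^5$. The product of the
dyadic solenoid complement with $\R^2$ is one such counterexample.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

If a complete manifold has nonnegative Ricci curvature, then the finitely
generated subgroups of its fundamental group grow polynomially. This
observation led Milnor \cite{Milnor68} to conjecture that the group itself
is finitely generated. Through the work of Gromov \cite{Gromov} and
Kapovitch--Wilking \cite{KW} the group is known to be virtually nilpotent,
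and Wilking \cite{Wilking} showed that it suffices to test the conjecture on
abelian groups.

The conjecture is true up to dimension three \cite{SY,Liu,Pan}. It is also
true under small linear diameter growth \cite{Sormani} and, in dimension
four, when the universal cover has Euclidean volume growth \cite{HH}; see
\cite{Huang} for recent work on the last condition in dimension five. In
general it is false. Bru\`e, Naber and Semola found counterexamples in
dimensions seven and six \cite{BNS7,BNS6}, and Wu and Yan \cite{WY} reached
dimensions five and four.

The fundamental groups of these counterexamples are infinite subgroups of
$\Q/\Z$. An aspherical manifold has torsion-free fundamental group, so they
leave open whether the conjecture holds for aspherical manifolds, or even
for quotients of $\R^n$. This class contains the classical manifolds with
positive Ricci curvature and infinite fundamental group
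\cite{Nabonnand,BB,Wei,BW}, which are vector bundles over tori and
nilmanifolds. It also contains the standard topological test case for the
conjecture, the complement of the dyadic solenoid in $\Sp^3$ \cite{SS}.

In this paper we show that the conjecture fails for quotients of $\R^n$ for
all $n\ge5$, and that the test case becomes a counterexample after
multiplication by $\R^2$.

\begin{definition}
An open $3$-manifold $S$ is \emph{solenoidal} if it is the union of solid
tori $V_0,V_1,\dots$ such that $V_j\subset\inte V_{j+1}$ and $V_j$ has
winding number $p_j\ge2$ in $V_{j+1}$.
\end{definition}

Such a manifold is aspherical, and its fundamental group is a noncyclic
subgroup of $\Q$. For the dyadic solenoid complement, $p_j=2$ and the group
is $\Z[1/2]$. Our main result is as follows.

\begin{theorem}\label{thm:main}
For every $n\ge5$ there is a complete Riemannian metric on $\R^n$ with
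$\Ric>0$ on which $\Q^{n-4}$ acts freely and properly discontinuously by
isometries.
\end{theorem}

\begin{corollary}\label{cor:abelian}
Let $A$ be a torsion-free abelian group of finite rank $r\ge1$. For every
$n\ge r+4$ there is a complete $n$-manifold with $\Ric>0$ whose fundamental
group is $A$ and whose universal cover is diffeomorphic to $\R^n$.
\end{corollary}

\begin{proof}
The group $A$ embeds in $A\otimes\Q\cong\Q^r\subset\Q^{n-4}$. Divide the
manifold of Theorem~\ref{thm:main} by $A$.
\end{proof}

No other nontrivial abelian group occurs for a complete aspherical manifold
with $\Ric\ge0$, because Milnor's growth estimate bounds the rank. The
dimension in Corollary~\ref{cor:abelian} is optimal to within one: by
Anderson \cite{Anderson}, a complete $n$-manifold with $\Ric>0$ has
$b_1\le n-3$, and passing to the cover associated with $\Z^r\subset A$ gives
$n\ge r+3$.

In dimension five we can identify the quotients.

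\begin{theorem}\label{thm:solenoid}
If $S$ is a solenoidal $3$-manifold, then $S\times\R^2$ admits a complete
Riemannian metric with $\Ric>0$.
\end{theorem}

By \cite{Liu,Pan}, the manifold $S$ itself has no complete metric with
$\Ric\ge0$.

\subsection{Sketch of the construction}

Write the group as an increasing union of lattices $\Lambda_j\subset\R^r$
with cyclic quotients $\Lambda_{j+1}/\Lambda_j$, and put
$T_j=\R^r/\Lambda_j$. The manifold will be an increasing union of
$D^4$-bundles $M_j\to T_j$, with $M_j$ winding around $M_{j+1}$ according to
the covering $T_j\to T_{j+1}$. To pass from one stage to the next we use the
key idea of Wu and Yan: take the mapping torus of a cyclic isometry that
permutes the holes of a Ricci-positive punctured ball, and then remove the
holonomy that this creates on the outer boundary.

The stages in \cite{WY} have strictly convex boundary. Ours cannot. A
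compact manifold with $\Ric>0$ and strictly convex boundary has finite
fundamental group, since it is a retract of its double, to which
Theorem~\ref{thm:gluing} and Myers' theorem apply. We therefore let the
torus \emph{shrink} towards infinity. This rules out the method of
\cite{WY} for removing the holonomy, in which the circle factor grows until
it is longer than the sphere. We proceed in three steps.

\emph{Step 1: blocks with a shrinking torus.} We warp the torus over the
punctured ball by a function that decreases away from the holes
(Lemma~\ref{lem:block}). The inner boundary of the block is then slightly
convex in the torus directions, and can absorb a sufficiently small
concavity of the previous stage.

\emph{Step 2: removing the holonomy.} The holonomy rotates the two
coordinate planes of $\mathbb C^2\supset\Sp^3$, and we treat one plane at a
time. We collapse the orbits of the rotation until they are much shorter
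than the torus, while the orbit space, a two-dimensional hemisphere, grows
like $s^{3/4}$. The growth of the hemisphere keeps the Ricci curvature
positive in the torus directions. Changing the rotation angle now has a
negligible effect on the curvature. Afterwards we inflate the orbits until
the sphere is round again (Lemma~\ref{lem:untwist}).

\emph{Step 3: returning to a cone.} We continue with an end on which the
sphere grows linearly and the torus shrinks ever more slowly
(Lemma~\ref{lem:cone}). The slope of this cone determines the next block.
The block determines how much concavity can be absorbed, and only then do we
decide where to cut the cone.

\begin{remark}[Dimension four]\label{rem:four}
We do not decide whether $S\times\R$, or any other aspherical $4$-manifold,
is a counterexample. If the orbit space in Step~2 has dimension $d$ and
grows like $s^\beta$, with $\beta<1$, then our estimate in the torus
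directions needs $d\beta>1$. With $\Sp^2$ in place of $\Sp^3$ one would have
$d=1$. This limits the method, but it is not a proof that no example exists.
\end{remark}

\subsection{Comparison with earlier constructions}

The equivariant cobordisms and their mapping tori are taken from \cite{WY}.
They rest on Perelman's necks \cite{Perelman}, and the underlying pattern of
adjoining one root at each scale goes back to \cite{BNS7}. Warped products
with a shrinking torus appear in \cite{Nabonnand,BB}. Shrinking a fiber in
order to suppress the curvature of a connection is a standard device; see,
for example, \cite{BW}. Our profile for the collapsing circle is modeled on
\cite[Lemma~A.1]{WY}. The new ingredient is Proposition~\ref{prop:end},
which removes the holonomy while the torus keeps shrinking and needs no
auxiliary sphere factor. This allows every stage to be a disk bundle, and
keeps the dimension at $r+4$.

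\subsection*{Organization of the paper}
Section~\ref{sec:topology} describes the topological model.
Section~\ref{sec:tools} states the two geometric results that we quote and
derives the curvature formulas. Section~\ref{sec:block} constructs the
metrics on the blocks, and Section~\ref{sec:end} removes the holonomy.
Theorem~\ref{thm:main} is proved in Section~\ref{sec:assembly}, and
Theorem~\ref{thm:solenoid} in Section~\ref{sec:further}.

\section{Topology of the tower of disk bundles}\label{sec:topology}

We begin with the underlying manifold. Fix $r\ge1$, and let $\Sp^3$ be the
unit sphere in $\mathbb C^2$. For $p\ge2$, let $P$ be the complement in
$D^4$ of the interiors of $p$ disjoint smooth closed balls contained in
$\inte D^4$. Write
\[
 \partial P=\partial_oP\sqcup\partial_iP,\qquad
 \partial_iP=I_0\sqcup\dots\sqcup I_{p-1}.
\]
Suppose we are given a diffeomorphism $\sigma$ of $P$ of order $p$ and
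diffeomorphisms $\iota_i\colon\Sp^3\to I_0$ and
$\iota_o\colon\Sp^3\to\partial_oP$ such that
\begin{equation}\label{eq:sigma}
 \sigma(I_k)=I_{k+1}\quad(k\in\Z/p),\qquad
 \sigma(\iota_o(z))=\iota_o(e^{2\pi\ii/p}z).
\end{equation}

Let $\Lambda\subset\Lambda'$ be lattices in $\R^r$ with $\Lambda'/\Lambda$
cyclic of order $p$, and put $T=\R^r/\Lambda$ and $T'=\R^r/\Lambda'$. Choose
an epimorphism $\chi\colon\Lambda'\to\Z/p$ with kernel $\Lambda$. Since
$\Lambda'$ is free, there is a linear form $\lambda\colon\R^r\to\R$ with
$e^{\ii\lambda(w)}=e^{2\pi\ii\chi(w)/p}$ for all $w\in\Lambda'$. The
associated \emph{block} is
\[
 W=(\R^r\times P)/\Lambda',\qquad w\cdot(x,y)=(x+w,\sigma^{\chi(w)}y).
\]
We write $\partial_iW$ and $\partial_oW$ for the parts of its boundary that
come from $\partial_iP$ and $\partial_oP$.

\begin{lemma}\label{lem:boundary}
The maps
\begin{align*}
 \Phi_i&\colon T\times\Sp^3\to\partial_iW,
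 &\Phi_i([x],z)&=[x,\iota_i(z)],\\
 \Phi_o&\colon T'\times\Sp^3\to\partial_oW,
 &\Phi_o([x],z)&=[x,\iota_o(e^{\ii\lambda(x)}z)]
\end{align*}
are diffeomorphisms.
\end{lemma}

\begin{proof}
The group $\Lambda'$ permutes the sets $\R^r\times I_k$ transitively. The
stabilizer of each is $\Lambda$, which acts trivially on $P$. This proves
the claim for $\Phi_i$. By \eqref{eq:sigma} and the choice of $\lambda$, the
diffeomorphism $(x,z)\mapsto(x,\iota_o(e^{\ii\lambda(x)}z))$ conjugates
translation by $w$ in the first factor to the action of $w$ on
$\R^r\times\partial_oP$. This proves the claim for $\Phi_o$.
\end{proof}

Now let $\Lambda_0\subset\Lambda_1\subset\cdots$ be lattices such that
$\Lambda_{j+1}/\Lambda_j$ is cyclic of order $p_j\ge2$. Put
$T_j=\R^r/\Lambda_j$, and let $W_j$ be any block for the pair
$\Lambda_j\subset\Lambda_{j+1}$. Set $M_0=T_0\times D^4$ and
\[
 M_{j+1}=M_j\cup_{\Phi_i}W_j\cup_{\Phi_o}
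 \bigl([0,1]\times T_{j+1}\times\Sp^3\bigr),
\]
so that $\partial M_{j+1}=T_{j+1}\times\Sp^3$. We call $M=\bigcup_jM_j$ a
\emph{tower} over $(\Lambda_j)$.

\begin{proposition}\label{prop:topology}
Let $M$ be a tower over $(\Lambda_j)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Each $M_j$ is a smooth $D^4$-bundle over $T_j$ whose projection
extends that of $\partial M_j=T_j\times\Sp^3$. The inclusion
$M_j\subset M_{j+1}$ covers the natural map $T_j\to T_{j+1}$.
\item $\pi_1(M)\cong\bigcup_j\Lambda_j$, and the universal cover of $M$ is
diffeomorphic to $\R^{r+4}$.
\item If $r=1$, then $\inte M_j$ is diffeomorphic to $\Sp^1\times\R^4$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $M_j$ is a bundle as in (i). Define $M_{j+1}\to T_{j+1}$ as the
composition $M_j\to T_j\to T_{j+1}$ on $M_j$, and as the coordinate $[x]$ on
the other two pieces. The maps $\Phi_i$ and $\Phi_o$ preserve $x$, so this
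is a smooth fiber bundle. Its fiber is obtained from $P$ by attaching a
collar to $\partial_oP$ and a $4$-disk to each $I_k$. By Cerf's theorem
\cite{Cerf}, every diffeomorphism of $\Sp^3$ extends over $D^4$. Hence the
fiber is $D^4$, and (i) follows by induction.

By (i), $\pi_1(M_j)=\Lambda_j$, and the inclusions of the stages induce the
inclusions of the lattices. Thus $\pi_1(M)=\bigcup_j\Lambda_j$, and each
$\pi_1(M_j)$ injects into it. Every component of the preimage of $\inte M_j$
in the universal cover $\widetilde M$ is therefore the universal cover of
$\inte M_j$. It is an $\R^4$-bundle over $\R^r$, hence diffeomorphic to
$\R^{r+4}$. A compact connected subset of $\widetilde M$ projects into some
$\inte M_j$, so it lies in one of these components. The Brown--Stallings
lemma \cite{Milnor64} says that a manifold in which every compact set lies
in an open set diffeomorphic to $\R^n$ is itself diffeomorphic to $\R^n$.
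This proves (ii).

If $r=1$, then $\inte M_j$ is the mapping torus of a diffeomorphism of
$\R^4$. This diffeomorphism preserves orientation, because the boundary
bundle is a product. It is therefore isotopic to the identity, which gives
(iii).
\end{proof}

\section{Ricci-positive gluing and curvature formulas}\label{sec:tools}

We quote two geometric results. Second fundamental forms of boundaries are
taken with respect to the outward unit normal $\nu$, with
$\II(X,Y)=\langle\nabla_X\nu,Y\rangle$. Thus a Euclidean ball has $\II>0$.

\begin{theorem}[{Perelman \cite[Section~4]{Perelman}; see also
\cite[Lemma~3.2]{WY}}]\label{thm:gluing}
Let two compact manifolds with $\Ric>0$ be glued by an isometry between
boundary components. If the sum of the two second fundamental forms is
positive definite, then the glued manifold has a smooth metric with
$\Ric>0$ that agrees with the given metrics outside any prescribed
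neighborhood of the interface.
\end{theorem}

\begin{theorem}[{Wu--Yan \cite[Theorem~B.1]{WY}}]\label{thm:WY}
Let $p\ge2$ and $\varepsilon>0$. The manifold $P$ has a metric $h$ with
$\Ric_h>0$ and an isometry $\sigma$ of order $p$ with the following
properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Each $I_k$ is a round sphere of radius one with $\II>-\varepsilon h$.
\item The boundary component $\partial_oP$ is a round sphere with $\II>0$.
\item The relations \eqref{eq:sigma} hold for a homothety
$\iota_o\colon\Sp^3\to\partial_oP$.
\end{enumerate}
\end{theorem}

In this situation we always take $\iota_i$ to be an isometry.

The next lemma separates the effect of a varying holonomy from the rest of
the Ricci tensor. Let $(B,g_B)$ be a Riemannian manifold with a function $s$
such that $|\nabla s|=1$, and write $u_s=\langle\nabla u,\nabla s\rangle$.
Let $f>0$ be a function on $B$, let $\ell>0$ and $\omega$ be functions of
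$s$, and let $\lambda$ be a linear form on $\R^r$. On
$B\times\Sp^1\times\R^r$ consider
\[
 g=g_B+f^2(\dd\psi+\omega\dd\lambda)^2+\ell^2|\dd x|^2 .
\]
Choose orthonormal coordinates on $\R^r$ with $\lambda=|\lambda|x_1$, and put
\[
 U=\frac{\partial_\psi}f,\qquad
 E_1=\frac{\partial_{x_1}-|\lambda|\omega\,\partial_\psi}\ell,\qquad
 E_k=\frac{\partial_{x_k}}\ell\quad(2\le k\le r),\qquad
 \vartheta=\frac{|\lambda|f\omega'}\ell .
\]

\begin{lemma}\label{lem:ricci}
With $\Hess$ and $\Delta$ taken on $B$,
\begin{align}
 \Ric_g|_{TB}&=\Ric_B-\frac{\Hess f}f-r\frac{\Hess\ell}\ell
   -\frac{\vartheta^2}2\dd s^2,\label{eq:ricB}\\
 \Ric_g(U,U)&=-\frac{\Delta f}f-r\frac{f_s\ell'}{f\ell}
   +\frac{\vartheta^2}2,\label{eq:ricU}\\
 \Ric_g(E_k,E_k)&=-\frac{\Delta\ell}\ell
   -(r-1)\Bigl(\frac{\ell'}\ell\Bigr)^2-\frac{f_s\ell'}{f\ell}
   -\frac{\vartheta^2}2\delta_{1k},\label{eq:ricE}\\
 \Ric_g(U,E_1)&=-\frac12\Bigl(\vartheta_s+\vartheta\Bigl(\Delta s
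   +2\frac{f_s}f+(r-1)\frac{\ell'}\ell\Bigr)\Bigr).\label{eq:ricUE}
\end{align}
All other components vanish.
\end{lemma}

\begin{proof}
The metric has the form $g_B+G$, where $G$ is a positive definite matrix
depending only on the point of $B$. Put $V=\sqrt{\det G}=f\ell^r$. For such
metrics the Ricci tensor has no components mixing the base and the fiber,
and
\begin{align*}
 \Ric_g|_{TB}&=\Ric_B-\Hess\log V
   -\tfrac14\tr(G^{-1}\dd G\otimes G^{-1}\dd G),\\
 G^{-1}\Ric_g|_{\mathrm{fiber}}&=-\frac1{2V}\dv(VG^{-1}\nabla G).
\end{align*}
These are the Riemannian submersion formulas \cite[9.36]{Besse} for flat
fibers and an integrable horizontal distribution.

Write $G=L^{\mathsf T}L$, where $L$ is the matrix of the coframe dual to
$U,E_1,\dots,E_r$, and set $N=\dd L\,L^{-1}$. Then
\[
 N=\begin{pmatrix}\dd\log f&\vartheta\dd s\\0&\dd\log\ell\end{pmatrix}
 \oplus(\dd\log\ell)\operatorname{Id}_{r-1},\qquad
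 G^{-1}\dd G=L^{-1}(N+N^{\mathsf T})L .
\]
The trace term in the first formula is therefore
$(\dd\log f)^2+r(\dd\log\ell)^2+\frac12\vartheta^2\dd s^2$, which gives
\eqref{eq:ricB}. In the frame $U,E_1,\dots,E_r$, the second formula becomes
\[
 \Ric_g|_{\mathrm{fiber}}
 =-\frac1{2V}\dv\bigl(V(N+N^{\mathsf T})\bigr)
  -\frac12(N^{\mathsf T}N-NN^{\mathsf T}),
\]
where products of one-forms are inner products. The matrix
$N^{\mathsf T}N-NN^{\mathsf T}$ vanishes outside its upper left $2\times2$
block. That block has diagonal entries $-\vartheta^2$ and $\vartheta^2$, and
off-diagonal entries $\vartheta(f_s/f-\ell'/\ell)$. This gives
\eqref{eq:ricU}--\eqref{eq:ricUE}.
\end{proof}

\section{Ricci-positive geometry of the blocks}\label{sec:block}

All our interfaces will carry metrics from a single family. Given a flat
torus $T=\R^r/\Lambda$ and a linear form $\lambda$, define on
$T\times\Sp^3$
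\begin{equation}\label{eq:family}
 g_{\ell,b,\omega_1,\omega_2}
 =\ell^2|\dd x|^2+b^2\sum_{k=1}^2|\dd z_k+\ii\omega_kz_k\dd\lambda|^2 .
\end{equation}
The local change of coordinates $z_k\mapsto e^{\ii\omega_k\lambda(x)}z_k$
turns it into the product metric $\ell^2|\dd x|^2+b^2g_{\Sp^3}$.

We call a boundary component, parametrized by $T\times\Sp^3$,
\emph{standard} if its induced metric is of the form \eqref{eq:family} and
its shape operator preserves the tangent spaces of the spheres
$\{[x]\}\times\Sp^3$. The eigenvalues of the shape operator on these spaces,
multiplied by $b$, are its \emph{spherical curvatures}. The eigenvalues on
their orthogonal complements, multiplied by $b$, are its \emph{horizontal
curvatures}. Both are invariant under scaling. Theorem~\ref{thm:gluing}
applies to two standard boundaries with the same induced metric as soon as
the two least spherical curvatures have positive sum and the two least
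horizontal curvatures have positive sum.

In the next lemma, $(P,h,\sigma)$ is either given by Theorem~\ref{thm:WY},
or is the ball of radius $\pi/4$ in the unit $4$-sphere with
$\sigma=\operatorname{Id}$. In the second case we take $\Lambda'=\Lambda$
and $\lambda=0$, so that $W=T\times D^4$, and statements about the inner
boundary are vacuous. In either case let $R$ be the radius of $\partial_oP$,
and fix $\mu>0$ such that $\II>(\mu/R)h$ along $\partial_oP$.

\begin{lemma}\label{lem:block}
For every $\delta>0$ there are $\kappa>0$ and a positive $\sigma$-invariant
function $v$ on $P$ with the following property. For all $b,\ell>0$, the
metric $b^2h+\ell^2v^2|\dd x|^2$ descends to a metric on $W$ with $\Ric>0$,
and:
\begin{enumerate}[label=\textup{(\roman*)}]
\item via $\Phi_i$, the inner boundary is standard with metric
$g_{\ell,b,0,0}$, spherical curvatures greater than $-\varepsilon$, and
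horizontal curvatures at least $\kappa$;
\item via $\Phi_o$, the outer boundary is standard with metric
$g_{\ell_o,b_o,1,1}$ for some $\ell_o,b_o>0$, spherical curvatures greater
than $\mu$, and horizontal curvatures greater than $-\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_1$ solve $\Delta u_1=-1$ with zero boundary values. Let $u_2$ be
harmonic, equal to $1$ on $\partial_iP$ and to $0$ on $\partial_oP$. Both
functions are nonnegative, and they are $\sigma$-invariant by uniqueness.
The Hopf lemma gives $\partial_\nu u_2>0$ on $\partial_iP$. Hence there is
$K>0$ such that $u=u_1+Ku_2$ satisfies $\partial_\nu u>0$ on $\partial_iP$.
For $\alpha>0$ put
\[
 v=\Bigl(\frac{1+\alpha u}{1+\alpha K}\Bigr)^{1/r}.
\]
Then $v=1$ on $\partial_iP$, $v$ is constant on $\partial_oP$, and $v\to1$
smoothly as $\alpha\to0$.

The Ricci tensor of $h+v^2|\dd x|^2$ is block diagonal. On $TP$ it equals
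$\Ric_h-r\Hess v/v$, which is positive for small $\alpha$. On a unit vector
tangent to $\R^r$ it equals
\[
 -\frac{\Delta(v^r)}{rv^r}=\frac{\alpha}{r(1+\alpha u)}>0 .
\]
The metric $b^2h+\ell^2v^2|\dd x|^2$ differs from this one by a homothety
and a dilation of $\R^r$, so it also has $\Ric>0$. It is invariant under
$\Lambda'$.

The induced boundary metrics follow from Lemma~\ref{lem:boundary} and the
identity
$\dd(e^{\ii\lambda(x)}z)=e^{\ii\lambda(x)}(\dd z+\ii z\dd\lambda)$. The
shape operator of the boundary is that of $\partial P$ in $(P,b^2h)$ on the
spheres, and is multiplication by $b^{-1}\partial_\nu\log v$ on their
orthogonal complements. Here $\nu$ is the unit normal for $h$. Fix $\alpha$
so small that also $R\,\partial_\nu\log v>-\delta$ on $\partial_oP$, and let
$\kappa>0$ be the minimum of $\partial_\nu\log v$ on $\partial_iP$.
\end{proof}

\section{Removing the holonomy along a shrinking torus}\label{sec:end}

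The outer boundary of a block has $\omega_1=\omega_2=1$, and the inner
boundary of the next block has $\omega_1=\omega_2=0$. This section connects
the two. Fix $T$, $\lambda$, $\ell_0>0$ and $s_0\ge20$, and put
\begin{equation}\label{eq:powers}
 \gamma=\frac1{100r},\qquad
 b(s)=(s/s_0)^{3/4},\qquad
 \ell(s)=\ell_0(s/s_0)^{-\gamma}\qquad(s\ge s_0).
\end{equation}

We first choose the profile of the collapsing circle. Let
$q\colon[0,\infty)\to[\frac1{10},1]$ be smooth and nonincreasing, with $q=1$
on $[0,1]$ and $q=\frac1{10}$ on $[2,\infty)$. Define $F$ by $F(t)=t$ on
$[0,1]$ and $tF'(t)=q(t)F(t)$. Then $t^2F''/F=tq'+q^2-q\le0$. Moreover,
$F(t)\le t$ everywhere and $F(t)=F(2)(t/2)^{1/10}$ for $t\ge2$. Hence
\begin{equation}\label{eq:F}
 F''\le0,\qquad F(t)\le2t^{1/10}.
\end{equation}
The positive lower bound on $q$ will supply the curvature that allows us to
inflate the circle again.

Let $a$ be a positive smooth function on an interval
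$J\subset[s_0,\infty)$ whose exponent $\xi=sa'/a$ satisfies
\begin{equation}\label{eq:xi}
 -\tfrac18\le\xi\le\tfrac78,\qquad |s\xi'|\le\tfrac1{10}.
\end{equation}
Let $\omega_1$ be a smooth function on $J$ and let $\omega_2$ be a constant.
On $J\times T\times\Sp^3$ put
\[
 \rho=b|z_1|,\qquad f=aF(\rho/a),\qquad\psi=\arg z_1,
\]
and
\begin{equation}\label{eq:collapsed}
 g=\dd s^2+g_{\ell,b,\omega_1,\omega_2}
   +(f^2-\rho^2)(\dd\psi+\omega_1\dd\lambda)^2 .
\end{equation}
The last term vanishes wherever $\rho\le a$. In particular it vanishes near
$\{z_1=0\}$, so $g$ is a smooth metric. It also vanishes on every slice on
which $a\ge b$.

\begin{lemma}\label{lem:estimate}
Put $\Theta=|\lambda|\,(f/\ell)\,(s|\omega_1'|+s^2|\omega_1''|)$. Then
\[
 \Ric_g\ge\frac1{s^2}\Bigl(\frac\gamma3-3\Theta-\frac{\Theta^2}2\Bigr)g .
\]
\end{lemma}

\begin{proof}
By continuity it suffices to work where $z_1\ne0$. The local change of
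coordinate $z_2\mapsto e^{\ii\omega_2\lambda(x)}z_2$ reduces us to the case
$\omega_2=0$. The pair $(|z_1|,z_2)$ ranges over an open unit hemisphere
$\Sp^2_+$, and $g$ has the form of Lemma~\ref{lem:ricci} with
\[
 B=J\times\Sp^2_+,\qquad g_B=\dd s^2+g^\perp,\qquad g^\perp=b^2g_{\Sp^2}.
\]

\emph{Step 1: Hessians on the base.} Put $Q=s^2/b^2$, so that
$Q\ge s_0^2\ge400$. For a function $\phi$ of $s$ we have
$\Hess\phi=\phi''\dd s^2+\phi'(b'/b)g^\perp$. The function $y=|z_1|$ is a
height function on $\Sp^2_+$, so its Hessian there is $-y\,g_{\Sp^2}$. It
follows that $\rho=by$ satisfies
\[
 \frac{\Hess\rho}\rho=\frac{b''}b\dd s^2-\frac{1-(b')^2}{b^2}g^\perp .
\]
Using \eqref{eq:powers} and \eqref{eq:xi}, we obtain
\begin{align}
 s^2\Ric_B&=\tfrac38\dd s^2+(Q-\tfrac38)g^\perp,\label{eq:h1}\\
 s^2\Hess\ell/\ell&=\gamma(1+\gamma)\dd s^2-\tfrac34\gamma\,g^\perp,
   \label{eq:h2}\\
 s^2\Hess\rho/\rho&=-\tfrac3{16}\dd s^2-(Q-\tfrac9{16})g^\perp,
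   \label{eq:h3}\\
 s^2\Hess a/a&=(s\xi'+\xi^2-\xi)\dd s^2+\tfrac34\xi\,g^\perp
   \le\tfrac14\dd s^2+g^\perp.\label{eq:h4}
\end{align}
In the last line we used $\frac1{10}+\frac9{64}<\frac14$.

\emph{Step 2: the collapsing circle.} Put $t=\rho/a$ and evaluate $F$ and
$q$ at $t$. Differentiating $f=aF(t)$ gives
\[
 \frac{\dd f}f=q\frac{\dd\rho}\rho+(1-q)\frac{\dd a}a,\qquad
 \frac{\Hess f}f=q\frac{\Hess\rho}\rho+(1-q)\frac{\Hess a}a
   +\frac{F''}F\dd t\otimes\dd t .
\]
The last term is negative semidefinite by \eqref{eq:F}. Since
$\frac1{10}\le q\le1$ and $Q\ge400$, equations \eqref{eq:h3} and
\eqref{eq:h4} give
\begin{equation}\label{eq:f}
 -\frac18\le\frac{sf_s}f\le\frac78,\qquad
 s^2\frac{\Hess f}f\le\frac14\dd s^2-10\,g^\perp .
\end{equation}

\emph{Step 3: the terms without $\vartheta$.} Let $\Ric^0$ be the tensor
obtained from \eqref{eq:ricB}--\eqref{eq:ricUE} by dropping all terms that
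contain $\vartheta$. By \eqref{eq:h1}, \eqref{eq:h2}, \eqref{eq:f} and
$r\gamma=\frac1{100}$,
\begin{align*}
 s^2\Ric^0|_{TB}&\ge\Bigl(\frac38-\frac14-\frac1{50}\Bigr)\dd s^2
   +Qg^\perp\ge\frac1{10}g_B,\\
 s^2\Ric^0(U,U)&\ge20-\frac14-\frac1{800}>1,\\
 s^2\Ric^0(E_k,E_k)&=\gamma\Bigl(\frac12-r\gamma+\frac{sf_s}f\Bigr)
   \ge\frac\gamma3 .
\end{align*}
Thus $\Ric^0\ge\frac13\gamma s^{-2}g$.

\emph{Step 4: the terms with $\vartheta$.} By the definition of $\vartheta$
and \eqref{eq:f}, we have $s|\vartheta|\le\Theta$ and
$s^2|\vartheta_s|\le\Theta$. Since $\Delta s=3/(2s)$,
\[
 s\Bigl|\Delta s+2\frac{f_s}f+(r-1)\frac{\ell'}\ell\Bigr|\le4 .
\]
Hence $s^2|\Ric_g(U,E_1)|\le3\Theta$. The remaining terms with $\vartheta$
are diagonal and have absolute value at most $\Theta^2/(2s^2)$.
\end{proof}

We can now remove one of the two twists.

\begin{lemma}\label{lem:untwist}
Let $s_1\ge s_0$ and let $\omega_2$ be a constant. There are $s_2>s_1$ and a
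metric $\dd s^2+g_s$ with $\Ric>0$ on $[s_1,s_2]\times T\times\Sp^3$ such
that
\[
 g_s=g_{\ell(s),b(s),1,\omega_2}\ \text{ near }s_1,\qquad
 g_s=g_{\ell(s),b(s),0,\omega_2}\ \text{ near }s_2 .
\]
The same holds with the roles of $z_1$ and $z_2$ exchanged.
\end{lemma}

\begin{proof}
We use \eqref{eq:collapsed}. Fix a smooth function $\zeta$ with $\zeta=1$ on
$(-\infty,1]$ and $\zeta=0$ on $[2,\infty)$. For $S>2s_1$, to be chosen
large, put
\[
 \omega_1(s)=\zeta(s/S),\qquad
 a(s)=2b(s_1)(s/s_1)^{-1/8}\quad(s_1\le s\le2S).
\]
Then $a>b$ near $s_1$, so the metric has the required form there. By
\eqref{eq:F}, on $[s_1,2S]$ we have
\[
 \frac f\ell\le\frac{2a^{9/10}b^{1/10}}\ell=Cs^{-3/80+\gamma},
\]
where $C$ does not depend on $S$. The exponent is negative. The function
$s|\omega_1'|+s^2|\omega_1''|$ is supported in $[S,2S]$ and bounded
independently of $S$. Therefore $\sup\Theta\to0$ as $S\to\infty$, and we fix
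$S$ so that $3\Theta+\Theta^2/2<\gamma/3$ everywhere.

Beyond $2S$ we have $\omega_1=0$ and $\Theta=0$. Extend $a$ by letting $\xi$
increase smoothly from $-\frac18$ to $\frac78$, subject to \eqref{eq:xi},
and then remain equal to $\frac78$. For large $s$ the ratio $a/b$ is a
constant multiple of $s^{1/8}$. Choose $s_2>2S$ with $a(s_2)>b(s_2)$. The
metric has the required form near $s_2$, and $\Ric>0$ throughout by
Lemma~\ref{lem:estimate}.
\end{proof}

With both twists removed, we abandon the power laws \eqref{eq:powers} and
return to a cone.

\begin{lemma}\label{lem:cone}
Let $s_3\ge s_0$. There are positive smooth functions $b$ and $\ell$ on
$[s_3,\infty)$, agreeing with \eqref{eq:powers} near $s_3$, such that
$\dd s^2+g_{\ell,b,0,0}$ has $\Ric>0$ and
\[
 b'\to c>0,\qquad b\,\ell'/\ell\to0\qquad(s\to\infty).
\]
\end{lemma}

\begin{proof}
Choose a smooth function $\eta>0$ with $\eta=1$ near $s_3$, with
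$0\le-s\eta'\le\eta/10$, and such that $\eta$ is a constant multiple of
$s^{-1/10}$ for large $s$. Put $\beta=1-\eta/4\in[\frac34,1)$, and continue
$b$ and $\ell$ by solving
\[
 sb'/b=\beta,\qquad s\ell'/\ell=-\gamma\eta .
\]
Then
\[
 s^2\frac{b''}b=-\frac{s\eta'}4-\frac{\beta\eta}4\le-\frac{13}{80}\eta,
 \qquad
 s^2\frac{\ell''}\ell=-\gamma s\eta'+\gamma\eta+\gamma^2\eta^2
 \le2\gamma\eta .
\]
In particular $b$ is concave, and $0<b'\le b'(s_3)<1$. The Ricci tensor of
the doubly warped product is diagonal. For unit vectors $E$ tangent to $T$
and $Y$ tangent to $\Sp^3$,
\begin{align*}
 \Ric(\partial_s,\partial_s)&=-3\frac{b''}b-r\frac{\ell''}\ell
   \ge\frac\eta{s^2}\Bigl(\frac{39}{80}-\frac1{50}\Bigr)>0,\\
 \Ric(E,E)&=\frac\gamma{s^2}\bigl(s\eta'+\eta(3\beta-1-r\gamma\eta)\bigr)
   \ge\frac{\gamma\eta}{s^2}\Bigl(\frac54-\frac1{10}-\frac1{100}\Bigr)>0,\\
 \Ric(Y,Y)&=2\frac{1-(b')^2}{b^2}-\frac{b''}b-r\frac{b'\ell'}{b\ell}>0 .
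\end{align*}
Since $\int^\infty\eta\dd s/s$ converges, $b/s$ tends to a limit $c>0$.
Hence $b'=\beta b/s\to c$ and $b\ell'/\ell=-\gamma\eta b/s\to0$.
\end{proof}

We combine these lemmas in the form needed for the induction. It is
essential that $\delta$ does not depend on the torus, the twist, or the two
initial radii.

\begin{proposition}\label{prop:end}
For every $\mu>0$ there is $\delta=\delta(\mu,r)>0$ with the following
property. For every flat torus $T=\R^r/\Lambda$, every linear form $\lambda$
and all $\ell_o,b_o>0$, the half-cylinder
$\mathcal E=[0,\infty)\times T\times\Sp^3$ has a metric $\dd s^2+g_s$ with
$\Ric>0$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\partial\mathcal E$ is standard with metric $g_{\ell_o,b_o,1,1}$,
spherical curvatures greater than $-\mu$, and horizontal curvatures equal to
$\delta$;
\item for large $s$ we have $g_s=g_{\ell(s),b(s),0,0}$, where $b'\to c>0$
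and $b\ell'/\ell\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $s_0=\max\{20,1/\mu\}$ and $\delta=\gamma/s_0$. By scaling we may assume
that $b_o=1$. Use \eqref{eq:powers} with $\ell_0=\ell_o$. Starting at $s_0$,
apply Lemma~\ref{lem:untwist} to $z_1$ with $\omega_2=1$. Then apply it to
$z_2$ with $\omega_1=0$, and finally apply Lemma~\ref{lem:cone}. Consecutive
pieces are given by the same formula near their common boundary, so they fit
together smoothly.

Near $s_0$ the twists are constant, and the metric is locally the doubly
warped product $\dd s^2+\ell^2|\dd x|^2+b^2g_{\Sp^3}$. The outward normal is
$-\partial_s$. Thus the boundary is standard, with spherical curvatures
$-b'(s_0)=-3/(4s_0)>-\mu$ and horizontal curvatures
$-b\ell'/\ell=\gamma/s_0$. Translating $s$ by $s_0$ completes the proof.
\end{proof}

\section{Construction of the complete manifold}\label{sec:assembly}

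We now alternate blocks with truncated copies of the half-cylinders
$\mathcal E$.

\begin{proposition}\label{prop:tower}
Let $\Lambda_0\subset\Lambda_1\subset\cdots$ be lattices in $\R^r$ such that
$\Lambda_{j+1}/\Lambda_j$ is cyclic of order $p_j\ge2$. Then some tower over
$(\Lambda_j)$ admits a complete metric with $\Ric>0$.
\end{proposition}

\begin{proof}
\emph{Step 1: the initial piece.} For the ball of radius $\pi/4$ in the unit
$4$-sphere we may take $\mu=\frac12$. Apply Lemma~\ref{lem:block} to it with
$\delta=\delta(\frac12,r)$ and $b=\ell=1$. This gives a metric with $\Ric>0$
on $T_0\times D^4$. Attach the half-cylinder $\mathcal E_0$ of
Proposition~\ref{prop:end} that has the same boundary metric. By
Lemma~\ref{lem:block}(ii) and Proposition~\ref{prop:end}(i), the sum of the
two second fundamental forms is positive definite.

\emph{Step 2: the induction.} Suppose that the last piece attached is a
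half-cylinder $\mathcal E_j$ over $T_j$, with functions $b,\ell$ and
limiting slope $c>0$ as in Proposition~\ref{prop:end}(ii). We make the
following choices, in this order.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Take $(P,h,\sigma)$ from Theorem~\ref{thm:WY} with $p=p_j$ and
$\varepsilon=c/2$. Let $W_j$ be a corresponding block for
$\Lambda_j\subset\Lambda_{j+1}$, with linear form $\lambda$. Fix $\mu$ as in
Section~\ref{sec:block}.
\item Take $\delta=\delta(\mu,r)$ from Proposition~\ref{prop:end}, and then
$v$ and $\kappa$ from Lemma~\ref{lem:block}.
\item Choose $L_j\ge3$ so large that $\mathcal E_j$ is untwisted near
$s=L_j$ and
\begin{equation}\label{eq:cut}
 b'>\frac c2,\qquad \frac{b\ell'}\ell>-\kappa\qquad\text{at }s=L_j .
\end{equation}
Discard the part $\{s>L_j\}$ of $\mathcal E_j$.
\item Give $W_j$ the metric $b(L_j)^2h+\ell(L_j)^2v^2|\dd x|^2$, and attach
it to the new boundary by $\Phi_i$.
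\item Attach to $\partial_oW_j$, by $\Phi_o$, the half-cylinder
$\mathcal E_{j+1}$ of Proposition~\ref{prop:end} for $T_{j+1}$, $\lambda$,
$\mu$, and the radii $\ell_o,b_o$ of $\partial_oW_j$.
\end{enumerate}
The boundary created in (c) is standard, with spherical curvatures $b'(L_j)$
and horizontal curvatures $(b\ell'/\ell)(L_j)$. By \eqref{eq:cut} and
Lemma~\ref{lem:block}(i), the identification in (d) is an isometry and the
sum of the second fundamental forms is positive definite. The same is true
in (e), by Lemma~\ref{lem:block}(ii) and Proposition~\ref{prop:end}(i).

\emph{Step 3: smoothing and completeness.} The union $M$ of all the pieces
is a tower over $(\Lambda_j)$. Its interfaces are compact, pairwise disjoint
and locally finite. Apply Theorem~\ref{thm:gluing} at each of them, in
pairwise disjoint neighborhoods that miss the slabs
$\{1\le s\le2\}\subset\mathcal E_j$. The result is a smooth metric on $M$
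with $\Ric>0$. On each slab it still has the form $\dd s^2+g_s$, so a curve
that crosses the slab has length at least one there. A curve that leaves
every compact set crosses infinitely many of these disjoint slabs, and
therefore has infinite length. Hence the metric is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $r=n-4$. Starting from $\Lambda_0=\Z^r$, enumerate $\Q^r$ and adjoin at
each step the first element that is not yet in the lattice. This gives
lattices $\Lambda_j$ with union $\Q^r$ whose successive quotients are
nontrivial finite cyclic groups. Let $M$ be the complete tower of
Proposition~\ref{prop:tower}. By Proposition~\ref{prop:topology}(ii), its
universal cover is diffeomorphic to $\R^n$ and its deck group is $\Q^r$. The
lifted metric has the required properties.
\end{proof}

\section{The five-dimensional quotients}\label{sec:further}

It remains to compare the towers of rank one with the products
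$S\times\R^2$. In dimension five a circle cannot be knotted, and the
framings of the successive solid tori can all be adjusted at once.

\begin{lemma}\label{lem:unique}
Let $X$ be a $5$-manifold that is the union of open sets
$U_j\cong\Sp^1\times\R^4$, $j\ge0$. Suppose that the closure of $U_j$ is a
compact subset of $U_{j+1}$, and that $\pi_1(U_j)$ has index $p_j\ge2$ in
$\pi_1(U_{j+1})$. Then the diffeomorphism type of $X$ is determined by the
sequence $(p_j)$.
\end{lemma}

\begin{proof}
Put $N=\Sp^1\times D^4$. In each $U_j$ choose a closed tube around the core
circle, so large that for $j\ge1$ its interior contains the closure of
$U_{j-1}$. These tubes exhaust $X$. After parametrizing them suitably, we
see that $X$ is the direct limit of orientation-preserving embeddings
$e_j\colon N\to\inte N$ of degree $p_j$ on $\pi_1$.

For an orientation-preserving embedding $e\colon N\to N$, let
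$\epsilon(e)\in\pi_1(GL^+_5(\R))=\Z/2$ be the class of the loop
$\theta\mapsto De(\theta,0)$, computed in the product framing of $N$. It is
an isotopy invariant, and the chain rule gives
\begin{equation}\label{eq:chain}
 \epsilon(e\circ e')=\deg(e')\,\epsilon(e)+\epsilon(e').
\end{equation}
We claim that two such embeddings into $\inte N$ with the same degree and
the same $\epsilon$ are ambient isotopic. Their core circles are homotopic,
hence isotopic by general position. By uniqueness of tubular neighborhoods,
the embeddings then differ, up to isotopy, by a map
$(\theta,y)\mapsto(\theta,A(\theta)y)$ with $A$ a loop in $SO(4)$. Since
$\pi_1(SO(4))\to\pi_1(GL_5^+(\R))$ is an isomorphism, equality of the
invariants means that $A$ is null-homotopic. The isotopy extension theorem
proves the claim; see \cite[Chapters~4 and~8]{Hirsch} for these standard
facts. Let $\tau$ be the diffeomorphism of $N$ defined in the same way by an
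essential loop $A$. It has degree one and $\epsilon(\tau)=1$.

Now let $X'$ be a second manifold with the same sequence $(p_j)$, and let
$e_j'$ be its embeddings. Consider the equations
\begin{equation}\label{eq:frames}
 p_jk_{j+1}+\epsilon(e_j)=\epsilon(e_j')+k_j\qquad(j\ge0)
\end{equation}
for unknowns $k_j\in\Z/2$. Any finite number of them can be solved by
downward recursion. By compactness of $(\Z/2)^{\mathbb N}$, they have a
common solution.

Put $\phi_0=\tau^{k_0}$. Suppose that $\phi_j$ is an orientation-preserving
diffeomorphism of $N$ of degree one with $\epsilon(\phi_j)=k_j$. By
\eqref{eq:chain} and \eqref{eq:frames}, the embeddings
$\tau^{k_{j+1}}\circ e_j$ and $e_j'\circ\phi_j$ have the same degree and the
same $\epsilon$. By the claim, there is a diffeomorphism $\phi_{j+1}$
isotopic to $\tau^{k_{j+1}}$ such that
$\phi_{j+1}\circ e_j=e_j'\circ\phi_j$. The maps $\phi_j$ together define a
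diffeomorphism $X\to X'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solenoid}]
Let $S=\bigcup_jV_j$ have winding numbers $p_j$. Put
$\Lambda_j=(p_0\cdots p_{j-1})^{-1}\Z$, and let $M$ be the complete
Ricci-positive tower given by Proposition~\ref{prop:tower}. By
Proposition~\ref{prop:topology}, the sets $\inte M_j$ satisfy the hypotheses
of Lemma~\ref{lem:unique} with the sequence $(p_j)$. So do the subsets
$\inte V_j\times\{y\in\R^2:|y|<j+1\}$ of $S\times\R^2$. Hence $M$ is
diffeomorphic to $S\times\R^2$.
\end{proof}

\end{document}
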